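\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\CC{{\mathbf C}}
\def\RR{{\mathbf R}}
\def\m{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\def\D{{\mathcal D}}
\def\G{{\mathcal G}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\DeclareMathOperator{\ord}{ord}
\let\epsilon\varepsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Convergence of formal plurisubharmonic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS classification: Primary: 32U25, 13A18. Secondary: 32U35, 32W20, 14H20}

\begin{abstract}
The Lelong numbers of a plurisubharmonic germ on all blowups of $(\CC^n,0)$ define a formal plurisubharmonic function on the space of valuations centered at the origin. Favre and Jonsson raised, for $n=2$, the problem of recognizing the functions obtained in this way. We prove in every dimension that three properties of a formal plurisubharmonic function are equivalent: its mass is finite; it comes from a germ on which the Monge--Amp\`ere operator is defined; it comes from a plurisubharmonic germ after every formal change of coordinates. When the mass is infinite we give a growth criterion, and we show that in generic formal coordinates no plurisubharmonic germ is even as singular as the given function. In dimension two we solve the problem up to equisingularity. Every possibly infinite Enriques diagram with real multiplicities satisfying the proximity inequalities is the diagram of a closed positive current, and all clusters with this diagram come from currents exactly when the multiplicities are square summable.
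\end{abstract}

\maketitle

Let $u$ be a plurisubharmonic (psh) function defined near the origin of $\CC^n$, and let $R=\CC[[z_1,\ldots,z_n]]$, with maximal ideal $\m$. Suppose that $E$ is a prime divisor lying over the origin on a smooth birational model $\pi:X\rightarrow\CC^n$. It defines a valuation $\nu=b^{-1}\ord_E$ of $R$, where $b=\ord_E(\m)$. We denote by $\D$ the set of these valuations, and we put
$$
\hat u(\nu)=b^{-1}\cdot(\mbox{generic Lelong number of $u\circ\pi$ along $E$}).
$$
The function $\hat u$ was introduced by Favre and Jonsson \cite{FJ2} for $n=2$, and by Boucksom, Favre and Jonsson \cite{BFJ} in general. They show that it determines many of the usual measurements of the singularity of $u$. When $n=2$, to give $\hat u$ is to give a positive measure on the valuative tree of \cite{FJ1}, which is called the tree measure of $u$.

These papers establish two restrictions on $\hat u$.
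\begin{enumerate}
\item[1.] The function $\hat u$ is an increasing limit of functions $\nu\mapsto c\,\nu(\fa)$, where $\fa$ is an $\m$-primary ideal. Up to sign, such limits are the \textit{formal psh functions} of \cite{BFJ}. We will call them formal singularities.
\item[2.] For $n=2$, a tree measure has no mass at the valuation of a divergent formal curve.
\end{enumerate}
We will say that a formal singularity is \textit{convergent} if it is of the form $\hat u$. The problem of deciding which formal singularities are convergent goes back to \cite{FJ2}. Favre and Jonsson remark there that a complete characterization of the measures arising from psh functions seems hard to obtain, and they give partial results, among them the second restriction above. The closest existence theorem known to us is global: Xia \cite[Theorem 4.10]{X} proves that every big and nef b-divisor is realized by a closed positive current. Applied to projective space, this gives the convergence of the formal singularities which are bounded on $\D$. The obstruction of Favre and Jonsson concerns unbounded ones.

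In this paper we find where the obstructions begin. The relevant invariant is the \textit{mass} of a formal singularity, which is the limit of the multiplicities $c^ne(\fa)$ of its approximations.
\par\vskip .2truein\noindent
$\bullet$ \textit{Psh functions are never identically $-\infty$, and $n\ge2$ except in Lemma \ref{Horace}. The operator $dd^c$ is normalized so that $(dd^c\log|z|)^n$ is the Dirac mass $\delta_0$.}
\vskip .2truein
In Section 1 we prove that the formal singularities of finite mass are exactly the singularities of the psh germs on which the Monge--Amp\`ere operator is defined (Theorem \ref{Finite}). For $n=2$ this describes completely the tree measures of psh functions of class $W^{1,2}$.

In Section 2 we show that no weaker formal condition ensures convergence. If the mass is infinite, then after a generic formal change of coordinates no psh germ is as singular as the given function (Theorem \ref{Infinite}). Finite mass is therefore equivalent to convergence in all formal coordinates (Corollary \ref{Main}). For an individual singularity of infinite mass in fixed coordinates we obtain only a necessary and sufficient condition of Cauchy--Hadamard type (Proposition \ref{Criterion}). Already for a smooth formal curve, such a condition must involve the size of coefficients.

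In Section 3 we take $n=2$ and solve the problem of Favre and Jonsson up to equisingularity. Every equisingularity class contains a convergent singularity (Theorem \ref{Enriques}). This extends to currents the theorem of Enriques that the proximity relations are the only constraints on the multiplicities of a plane curve. A class consists entirely of convergent singularities if and only if its multiplicities are square summable (Corollary \ref{Plane}). We conclude with two examples. The first shows that restrictions 1 and 2 are not sufficient, and the second shows that a measure dominated by a tree measure need not be one.

\section{Singularities of finite mass}

The purpose of this section is to construct psh functions with a prescribed singularity from an estimate on the colengths of its ideals.

We write $B_r$ for the open ball of radius $r$ centered at the origin, and $\lambda(u)$ for the Lelong number of $u$ at the origin. An $\m$-primary ideal $\fa$ is generated by polynomials $f_1,\ldots,f_s$, and we put $|\fa|=\sum|f_i|$. For $\nu=b^{-1}\ord_E\in\D$ we put $A(\nu)=b^{-1}(1+\ord_E(\mbox{Jac}\,\pi))$. We will use the following standard properties, for which we refer to \cite{Si}, \cite{FJ2} and \cite{BFJ}.
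\begin{enumerate}
\item[(P1)] The map $u\mapsto\hat u(\nu)$ is additive and positively homogeneous, and sends $\log|f|$ to $\nu(f)$. It is upper semicontinuous for $L^1_{\rm loc}$ convergence on a fixed neighborhood of the origin. If $u\le v+O(1)$ then $\hat u\ge\hat v$. There is a constant $C_\nu$ such that $\hat u(\nu)\le C_\nu\lambda(u)$ for all $u$.
\item[(P2)] We have $\hat u(\nu)\ge c\,\nu(\fa)$ for all $\nu\in\D$ if and only if $u\le c\log|\fa|+O(1)$ near the origin. This is Siu's theorem on a log resolution of $\fa$.
\item[(P3)] If $f$ is holomorphic and $|f|^2e^{-2u}$ is integrable near the origin, then $\nu(f)\ge\hat u(\nu)-A(\nu)$.
\end{enumerate}

An \textit{algebraic singularity} is a function $h(\nu)=c\,\nu(\fa)$ on $\D$, where $c\ge0$ is rational and $\fa$ is $\m$-primary. For a positive integer $m$, let
$$
I_m(h)=\{f\in R\mid\nu(f)\ge mh(\nu)\mbox{ for all }\nu\in\D\}.
$$
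When $mc$ is an integer this is the integral closure of $\fa^{mc}$. In general it suffices to test the inequality at the Rees valuations of $\fa$, which we call the Rees valuations of $h$; by convention there are none if $c=0$. They are finite in number, and $h$ is positive at each of them. We have (see \cite{SH})
\begin{equation}\label{eqHS}
\dim_{\CC}R/I_m(h)=e(h)\frac{m^n}{n!}+o(m^n),\qquad\mbox{where }e(h)=c^ne(\fa).
\end{equation}
In particular $e(h)$ depends only on $h$, and increases with $h$.

\begin{definition}\label{Def1}
A \textit{formal singularity} is a function $g:\D\rightarrow\RR_{\ge0}$ which is the pointwise limit of an increasing sequence of algebraic singularities $g_j$. Its \textit{mass} is $e(g)=\lim e(g_j)\in[0,\infty]$. It is \textit{convergent} if $g=\hat u$ for some psh germ $u$.
\end{definition}

The mass does not depend on the sequence. Indeed, let $h\le g$ be algebraic and let $0<\theta<1$ be rational. For large $j$ the inequality $\theta h\le g_j$ holds at the Rees valuations of $h$, and hence everywhere. Thus $e(g)$ is the supremum of $e(h)$ over all algebraic $h\le g$. Whenever a formal singularity $g$ is given, $g_j$ will denote a sequence as in the definition.

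Fix a ball $B=B_r$. The Green function of an algebraic singularity $h(\nu)=c\,\nu(\fa)$ is
$$
G_h=\sup\{u\mid u\mbox{ is psh on }B,\ u\le0,\ \hat u\ge h\}.
$$
By (P2) and \cite{RS}, it is psh, it is equal to $c\log|\fa|+O(1)$ near the origin, it is locally bounded and maximal on $B\setminus\{0\}$, and it tends to $0$ at the boundary. The residual Monge--Amp\`ere mass of $\log|\fa|$ is $e(\fa)$ (see \cite{D2}), so that
\begin{equation}\label{eqMA}
(dd^cG_h)^n=e(h)\delta_0.
\end{equation}
If $g$ is a formal singularity, the functions $G_{g_j}$ decrease. Their limit $G_g$ is either identically $-\infty$, or a psh function with $\hat G_g\ge g$. Limits of this kind are studied by Rashkovskii in \cite{R}. The difficulty is that the limit may be more singular than $g$.

\begin{lemma}\label{Envelope}
Suppose that for every $\nu\in\D$ and every $t>g(\nu)$ there is a psh function $u$ on $B$, bounded above, such that $\hat u\ge g$ and $\hat u(\nu)\le t$. Then $G_g$ is psh and $\hat G_g=g$.
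\end{lemma}

\begin{proof}
For such a function we have $u-\sup_Bu\le G_{g_j}$ for all $j$, and hence $u-\sup_Bu\le G_g$. Thus $G_g$ is psh, and $g(\nu)\le\hat G_g(\nu)\le t$.
\end{proof}

The next lemma is a count of linear conditions, in the manner of Siegel's lemma.

\begin{lemma}\label{Count}
Suppose that $h\le h'$ are algebraic singularities, that $\epsilon>0$ satisfies $e(h')-e(h)<\epsilon^n$, and that $f\in I_{m_0}(h)$. Then for all large $k$ there is a nonzero polynomial $P$ of degree at most $\epsilon km_0$ such that $f^kP\in I_{km_0}(h')$.
\end{lemma}

\begin{proof}
Put $m=km_0$. Multiplication by $f^k$ maps the polynomials of degree at most $\epsilon m$ to $I_m(h)/I_m(h')$. The source has dimension at least $\epsilon^nm^n/n!$. By (\ref{eqHS}), the target has dimension $(e(h')-e(h))m^n/n!+o(m^n)$. Hence the kernel is nonzero for large $k$.
\end{proof}

We recall the classes introduced by Cegrell in \cite{Ce}. A psh function belongs to ${\mathcal F}(B)$ if it is a decreasing limit of bounded psh functions which tend to $0$ at the boundary and have uniformly bounded total Monge--Amp\`ere masses. A nonpositive psh function belongs to ${\mathcal E}(B)$ if it is locally equal to elements of ${\mathcal F}(B)$. The Monge--Amp\`ere operator is defined on ${\mathcal E}(B)$ and is continuous along decreasing sequences, and this is its natural domain \cite{Ce}, \cite{B2}. We say that a germ is \textit{in the domain of the Monge--Amp\`ere operator} if, up to a constant, it belongs to ${\mathcal E}(B_r)$ for some $r$. By \cite[Lemma 4.1]{ACCP}, if $u\le v$ are in ${\mathcal E}(B)$, then
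\begin{equation}\label{eqComp}
(dd^cv)^n(\{0\})\le(dd^cu)^n(\{0\}).
\end{equation}

\begin{theorem}\label{Finite}
A formal singularity $g$ has finite mass if and only if $g=\hat u$ for a psh germ $u$ in the domain of the Monge--Amp\`ere operator. In that case we have, on every ball $B=B_r$,
$$
G_g\in{\mathcal F}(B),\qquad\hat G_g=g,\qquad(dd^cG_g)^n=e(g)\delta_0.
$$
\end{theorem}

\begin{proof}
Suppose that $g=\hat u$ with $u\in{\mathcal E}(B)$. Then $u\le G_{g_j}$, and (\ref{eqMA}) and (\ref{eqComp}) give $e(g_j)\le(dd^cu)^n(\{0\})$ for all $j$. Thus $e(g)$ is finite.

Now suppose that $e(g)$ is finite. We will verify the hypothesis of Lemma \ref{Envelope}. Fix $\nu\in\D$ and $\epsilon>0$. Choose $i$ such that $e(g)-e(g_i)<\epsilon^n$, and then choose $m_0$ and a polynomial $f\in I_{m_0}(g_i)$ with $\nu(f)=m_0g_i(\nu)$. For each $j\ge i$, Lemma \ref{Count} provides a multiple $m_j=k_jm_0$ of $m_0$ and a nonzero polynomial $P_j$ of degree at most $\epsilon m_j$ such that
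\begin{equation}\label{eqSiegel}
f^{k_j}P_j\in I_{m_j}(g_j).
\end{equation}
We normalize $P_j$ so that $\sup_B|P_j|=1$, and put $v_j=m_j^{-1}\log|P_j|$. By the Bernstein--Walsh inequality, $v_j\le\epsilon\log^+(|z|/r)$ on $\CC^n$. Since $\sup_Bv_j=0$, a subsequence converges in $L^1_{\rm loc}(\CC^n)$ to a psh function $v$, which satisfies the same inequality. The maximum of $v$ on $|z|\le e^s$ is a convex function of $s$, so it follows that $\lambda(v)\le\epsilon$.

Let $u=m_0^{-1}\log|f|+v$. By (\ref{eqSiegel}), the singularity of $m_0^{-1}\log|f|+v_j$ is at least $g_j$. The semicontinuity in (P1) now shows that $\hat u\ge g$. On the other hand,
$$
\hat u(\nu)=g_i(\nu)+\hat v(\nu)\le g(\nu)+C_\nu\epsilon.
$$
As $\epsilon$ is arbitrary, Lemma \ref{Envelope} applies, and $\hat G_g=g$.

The functions $\max(G_{g_j},-j)$ are bounded and decrease to $G_g$. The $j$-th one agrees with $G_{g_j}$ near the boundary, so its total mass is $e(g_j)\le e(g)$. Hence $G_g\in{\mathcal F}(B)$. The last formula follows by passing to the limit in (\ref{eqMA}).
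\end{proof}

For $n=2$, B{\l}ocki \cite{B1} has shown that the domain of the Monge--Amp\`ere operator consists of the psh functions in the Sobolev space $W^{1,2}_{\rm loc}$. This gives the following statement.

\begin{corollary}
Suppose that $n=2$. The singularities of psh germs of class $W^{1,2}$ are exactly the formal singularities of finite mass.
\end{corollary}

\section{Singularities of infinite mass}

When the mass is infinite, convergence depends on the coordinates. We first express it as a growth condition on the ideals $I_m(g_j)$. We then show that a formal change of coordinates can always destroy it. In both arguments we pass from psh functions to holomorphic functions by the method of Demailly \cite{D1}.

\begin{lemma}\label{OT}
There is a constant $\kappa>0$, depending only on $n$ and $r$, with the following property. Suppose that $u\le0$ is psh on $B_{2r}$, and that $x\in B_r$ satisfies $u(x)>-\infty$. Then there is a holomorphic function $f$ on $B_r$ such that $|f|\le1$, $|f(x)|\ge\kappa e^{u(x)}$ and $|f|^2e^{-2u}$ is integrable.
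\end{lemma}

\begin{proof}
The theorem of Ohsawa and Takegoshi \cite{OT} gives $f$ on $B_{2r}$ with $f(x)=e^{u(x)}$ and $\int|f|^2e^{-2u}\le C(n,r)$. Since $u\le0$, the mean value inequality bounds $|f|$ on $B_r$ in terms of $n$ and $r$. We divide $f$ by this bound.
\end{proof}

Let $r>0$ be given. For each $\nu=b^{-1}\ord_E\in\D$, choose local coordinates $w=(w_1,w')$ on $X$ in which $E$ is defined by $w_1=0$. We scale them so that they are valid near the closed unit polydisc, and so that $\pi$ maps this polydisc into $B_r$. If $f$ is holomorphic on $B_r$, write $f\circ\pi=\sum a_i(w')w_1^i$ and put
$$
|f|_{\nu,t}=\max_{i\le bt}\ \sup|a_i|,
$$
the supremum being taken over the unit polydisc. This number vanishes exactly when $\nu(f)>t$.

\begin{proposition}\label{Criterion}
A formal singularity $g$ is convergent if and only if the following holds for some $r>0$. For every $\nu\in\D$ and every $t>g(\nu)$ there is a constant $C>0$ such that, for every $j$, there exist $m\ge1$ and $f\in I_m(g_j)$, holomorphic on $B_r$, with
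$$
\sup_{B_r}|f|\le1\quad\mbox{and}\quad|f|_{\nu,mt}\ge C^{-m}.
$$
\end{proposition}

\begin{proof}
For $u$ psh on $B_r$ and $0<s\le1$, let $M(u,s)$ be the maximum of $u\circ\pi$ on the part of the closed unit polydisc where $|w_1|\le s$. Then $M(u,s)/\log s$ tends to $b\,\hat u(\nu)$ as $s\rightarrow0$.

Suppose that the condition holds. We have $m^{-1}\log|f|\le G_{g_j}$ on $B_r$, so the Cauchy inequalities give $M(G_{g_j},s)\ge bt\log s-\log C$. This inequality passes to the decreasing limit $G_g$. Hence $G_g$ is psh and $\hat G_g(\nu)\le t$, and it follows that $\hat G_g=g$.

Conversely, suppose that $g=\hat u$, where $u\le0$ is psh on $B_{2r}$. Choose $t'>g(\nu)$ and $\theta>1$ with $\theta t'<t$. There are $0<s\le\frac12$ and a point $w$ of the polydisc such that $|w_1|\le s$ and $u(\pi(w))\ge bt'\log s$. Let $f$ be given by Lemma \ref{OT} for the function $\theta mu$ and the point $\pi(w)$. Applying (P3) at the Rees valuations of $g_j$, we see that $f\in I_m(g_j)$ when $m$ is large. Since $\sup|a_i|\le1$ for all $i$,
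$$
\kappa s^{\theta mbt'}\le|f(\pi(w))|\le2|f|_{\nu,mt}+2s^{mbt}.
$$
For large $m$ the left side exceeds $4s^{mbt}$. The condition therefore holds with $C=s^{-bt}$.
\end{proof}

Let $\G$ be the group of formal changes of coordinates $\Phi=(\Phi_1,\ldots,\Phi_n)$ fixing the origin. For $k\ge2$, let $\G_k$ be the normal subgroup of those which are congruent to the identity modulo $\m^k$. The cosets of the $\G_k$ form a basis of the $\m$-adic topology of $\G$. This topology is defined by a complete metric, so Baire's theorem applies to it.

For an ideal $I$ we put $\Phi_*I=\{f\in R\mid f\circ\Phi\in I\}$, and for $\nu\in\D$ we put $(\Phi_*\nu)(f)=\nu(f\circ\Phi)$. The map $\Phi_*$ permutes $\D$, since $\D$ consists of the normalized Rees valuations of the $\m$-primary ideals of $R$. We let $\G$ act on formal singularities by $(\Phi_*g)(\Phi_*\nu)=g(\nu)$. This action takes $c\,\nu(\fa)$ to $c\,\nu(\Phi_*\fa)$, and it preserves the mass.

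We will say that $\Phi$ is \textit{$d$-free} for an ideal $I$ if $P\circ\Phi\notin I$ for every nonzero polynomial $P$ of degree less than $d$. The following lemma is proved by a variant of the Horace method of Hirschowitz \cite{H}. For $n=2$, bounds of this type for the general member of an isomorphism class of finite schemes appear in the work of Shustin \cite{Sh}. We need all dimensions, and changes of coordinates close to the identity.

\begin{lemma}\label{Horace}
Let $n\ge1$, $k\ge2$ and $d\ge1$ be integers, and put
$$
K(n,k)=\prod_{i=1}^{n-1}(k^i+2^i).
$$
Suppose that $I\subset R$ is an ideal of finite colength $\ell\ge K(n,k)d^n$. Then some $\Phi\in\G_k$ is $d$-free for $I$.
\end{lemma}

\begin{proof}
We have $\m^\ell\subset I$. To be $d$-free is thus a Zariski open condition on the class of $\Phi$ modulo $\m^\ell$, and for $\Phi\in\G_k$ these classes form an affine space. It is also an open condition on $I$, viewed in the Grassmannian of subspaces of codimension $\ell$ of $R/\m^\ell$. The conclusion of the lemma is invariant under linear changes of coordinates, because they normalize $\G_k$ and preserve degrees.

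If $I\subset\m^d$, the identity is $d$-free. This covers the case $n=1$, and we proceed by induction on $n$. We may assume, after a linear change of coordinates, that $I$ contains an element $f$ such that $f(0,\ldots,0,z_n)$ has order less than $d$. Write $z=(z',z_n)$. As $t\rightarrow0$, the images of $I$ under the substitutions $(z',z_n)\mapsto(tz',z_n)$ tend to an ideal of colength $\ell$ which contains $f(0,z_n)$. By openness it is enough to treat this limit. We may therefore assume that $z_n^d\in I$.

Let $I_j=(I:z_n^j)$, let $I_j'$ be its image in $R'=R/(z_n)=\CC[[z']]$, and let $\ell_j$ be the colength of $I_j'$. The sequence $\ell_j$ is nonincreasing. The exact sequences
$$
0\rightarrow R/I_{j+1}\stackrel{z_n}{\longrightarrow}R/I_j\rightarrow R'/I_j'\rightarrow0
$$
show that $\ell=\ell_0+\cdots+\ell_{d-1}$. Put $K'=K(n-1,k)$, and let $q_j\ge0$ be the largest integer with $K'(q_jd)^{n-1}\le\ell_j$. Let $s$ be the number of indices $j$ for which $q_j\ge k$. We have $\ell_j<K'(2q_jd)^{n-1}$ for $j<s$, and $\ell_j<K'(kd)^{n-1}$ for $j\ge s$. Since $\ell\ge K'(k^{n-1}+2^{n-1})d^n$, adding these inequalities gives
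\begin{equation}\label{eqSum}
q_0^{n-1}+\cdots+q_{s-1}^{n-1}>d.
\end{equation}

For a polynomial $\varphi\in x^k\CC[x]$, consider the polynomial automorphism
$$
T_\varphi(z)=(z_1,\ z_2+\varphi(z_1),\ \ldots,\ z_n+\varphi(z_{n-1})).
$$
Let $Q_\varphi$ be the last component of its inverse. If $\varphi$ has degree $q\ge k$, then $Q_\varphi$ has degree $q^{n-1}$. If $\Psi$ is a formal change of the coordinates $z'$ which is congruent to the identity modulo $\m^k$, put
$$
\Phi_{\varphi,\Psi}(z)=T_\varphi(\Psi(z'),z_n).
$$
Then $\Phi_{\varphi,\Psi}\in\G_k$ and $Q_\varphi\circ\Phi_{\varphi,\Psi}=z_n$.

For $0\le j\le s$ let $d_j=\min(d,\sum_{j\le i<s}q_i^{n-1})$. We will show by descending induction on $j$ that there is a pair $(\varphi,\Psi)$, with $\deg\varphi\le q_j$, such that $\Phi_{\varphi,\Psi}$ is $d_j$-free for $I_j$. By (\ref{eqSum}), the case $j=0$ is the lemma. For $j=s$ we have $d_s=0$, and we take $\varphi=0$ and any $\Psi$.

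Let $j<s$. The pairs with $\deg\varphi\le q_j$, where $\Psi$ is taken modulo $\m^\ell$, form an affine space. Each of the following conditions defines a nonempty Zariski open subset of it.
\begin{enumerate}
\item[a)] The degree of $\varphi$ is $q_j$.
\item[b)] $\Psi$ is $(q_jd)$-free for $I_j'$.
\item[c)] $\Phi_{\varphi,\Psi}$ is $d_{j+1}$-free for $I_{j+1}$.
\end{enumerate}
For b) this follows from the induction on $n$, and for c) from the induction on $j$, since $q_{j+1}\le q_j$. Choose a pair satisfying all three, and write $\Phi=\Phi_{\varphi,\Psi}$.

Suppose that $\deg P<d_j$ and $P\circ\Phi\in I_j$. The polynomial $P_0(z')=P(T_\varphi(z',0))$ has degree less than $q_jd$, and $P_0\circ\Psi\in I_j'$. By b), $P_0=0$. Thus $z_n$ divides $P\circ T_\varphi$, which means that $P=Q_\varphi P_1$ for a polynomial $P_1$. Now $z_n\cdot(P_1\circ\Phi)\in I_j$, so that $P_1\circ\Phi\in I_{j+1}$. By a), $\deg P_1<d_j-q_j^{n-1}\le d_{j+1}$. By c), $P_1=0$, and hence $P=0$.
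\end{proof}

Conjugating by a small homothety makes the coefficients of $\Phi$ large, and turns this statement on polynomials into one on all bounded holomorphic functions.

\begin{lemma}\label{Rescale}
Let $I$, $k$ and $d$ be as in Lemma \ref{Horace}, and let $r>0$. There is a polynomial map $\Psi\in\G_k$ with the following property. If $f$ is holomorphic on $B_r$, $|f|\le1$ and $f\circ\Psi\in I$, then $|f|\le2^{2-d}$ on $B_{r/2}$.
\end{lemma}

\begin{proof}
For $t>0$ let $J_t=\{F(tz)\mid F\in I\}$, and let $J_0$ be the limit of these ideals as $t\rightarrow0$. It has colength $\ell$. By Lemma \ref{Horace}, some $\Phi\in\G_k$ is $d$-free for $J_0$, and by truncation we may take $\Phi$ to be polynomial. Fix a norm on $R/\m^\ell$, and note that $d\le\ell$. There is $\eta>0$ such that, for all small $t$ and all polynomials $P$ of degree less than $d$,
\begin{equation}\label{eqDist}
\mbox{dist}(P\circ\Phi,\,J_t/\m^\ell)\ge\eta\|P\|.
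\end{equation}
We will show that $\Psi(z)=t\Phi(z/t)$ has the required property when $t$ is small.

Let $f$ be as in the statement, and let $f=\sum f_i$ be its expansion in homogeneous polynomials. We have $|f_i|\le1$ on $B_r$. Since $f\circ\Psi\in I$, the series $f(t\Phi(z))=\sum t^if_i\circ\Phi$ belongs to $J_t$. Modulo $\m^\ell$, it differs by $O(t^d)$ from $P\circ\Phi$, where $P=\sum_{i<d}t^if_i$. Here and below the implied constants are independent of $f$ and $t$. By (\ref{eqDist}) we have $\|P\|=O(t^d)$, so that $\|f_i\|=O(t)$ for $i<d$. On $B_{r/2}$ we obtain
$$
|f|\le O(t)+\sum_{i\ge d}2^{-i}=O(t)+2^{1-d},
$$
which is at most $2^{2-d}$ for small $t$.
\end{proof}

\begin{theorem}\label{Infinite}
Suppose that $g$ is a formal singularity of infinite mass. Then the set of $\Phi\in\G$ for which there exists a psh germ $u$ with $\hat u\ge\Phi_*g$ is meagre in $\G$.
\end{theorem}

\begin{proof}
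For a rational number $r>0$ and an integer $p\ge1$, let $Z_{r,p}$ be the set of $\Phi$ for which there are a psh function $u\le0$ on $B_{2r}$ and a point $x\in B_{r/2}$ such that
$$
\hat u\ge\Phi_*g\quad\mbox{and}\quad u(x)\ge-p.
$$
The set in the statement is the union of the $Z_{r,p}$, so it suffices to show that each of them is nowhere dense. Let $\Phi_0\in\G$ and $k\ge2$. We must find a nonempty open subset of $\G_k\circ\Phi_0$ which does not meet $Z_{r,p}$.

Since $\Phi_{0*}g$ has infinite mass, there is an algebraic singularity $h(\nu)=c\,\nu(\fa)$ with
$$
h\le\Phi_{0*}g\quad\mbox{and}\quad e(h)>n!\,K(n,k)(4p)^n.
$$
Put $d=4pm$, where $m$ is chosen so large that the following hold.
\begin{enumerate}
\item[a)] The colength of $I_m(h)$ is at least $K(n,k)d^n$.
\item[b)] We have $mh(\nu)\ge A(\nu)$ for every Rees valuation $\nu$ of $h$.
\item[c)] We have $2^{2-d}<\kappa e^{-2pm}$, where $\kappa$ is the constant of Lemma \ref{OT}.
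\end{enumerate}
This is possible by (\ref{eqHS}) and because $2^4>e^2$. Let $\Psi\in\G_k$ be the polynomial map given by Lemma \ref{Rescale} for the ideal $I_m(h)$. Choose $N\ge k$ with $\m^N\subset\fa$. The maps $\Theta\circ\Phi_0$, where $\Theta\equiv\Psi$ modulo $\m^N$, form a nonempty open subset of $\G_k\circ\Phi_0$.

Suppose that one of them belongs to $Z_{r,p}$, and let $u$ and $x$ be as in the definition of this set. Since $\Theta_*\fa=\Psi_*\fa$, we have $\hat u\ge\Theta_*h=\Psi_*h$. The map $\Psi$ is biholomorphic near the origin, so (P2) gives $u\circ\Psi\le c\log|\fa|+O(1)$. Let $f$ be given by Lemma \ref{OT} for the function $2mu$ and the point $x$. Then $|f\circ\Psi|^2e^{-4m\,u\circ\Psi}$ is integrable near the origin. By (P3) and b),
$$
\nu(f\circ\Psi)\ge2mh(\nu)-A(\nu)\ge mh(\nu)
$$
at every Rees valuation of $h$. Hence $f\circ\Psi\in I_m(h)$, and Lemma \ref{Rescale} yields
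$$
\kappa e^{-2pm}\le|f(x)|\le2^{2-d}.
$$
This contradicts c).
\end{proof}

Since the mass is invariant under $\G$, Theorems \ref{Finite} and \ref{Infinite} together with Baire's theorem give the following equivalences.

\begin{corollary}\label{Main}
For a formal singularity $g$, the following are equivalent.
\begin{enumerate}
\item[1.] The mass of $g$ is finite.
\item[2.] We have $g=\hat u$ for a psh germ $u$ in the domain of the Monge--Amp\`ere operator.
\item[3.] For every $\Phi\in\G$, the singularity $\Phi_*g$ is convergent.
\item[4.] For every $\Phi$ in a nonmeagre subset of $\G$, there is a psh germ $u$ with $\hat u\ge\Phi_*g$.
\end{enumerate}
\end{corollary}

\section{Enriques diagrams of currents in the plane}

From now on $n=2$ and $z=(x,y)$. We will show that the obstruction of Theorem \ref{Infinite} can always be removed by moving the free infinitely near points of the singularity.

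We use the theory of infinitely near points and complete ideals as in \cite{Ca} and Appendix 5 of \cite{ZS}. Let $p$ be the origin $o$ or a point infinitely near to it, and let $E_p$ be the exceptional curve of its blowup. Put $b_p=\ord_{E_p}(\m)$ and $\nu_p=b_p^{-1}\ord_{E_p}$. These valuations exhaust $\D$. We write $q\rightarrow p$ if $q$ is proximate to $p$, that is, if $q$ lies on $E_p$ or on one of its strict transforms. A point $q\ne o$ is proximate to one point or to two, and is accordingly called free or satellite. In both cases $b_q=\sum_{q\rightarrow p}b_p$. We denote by $\fp_p$ the simple complete ideal attached to $p$. Its general element is an irreducible germ of order $b_p$ whose strict transform meets $E_p$ transversally at a general point.

The \textit{multiplicities} $m_q=m_q(g)$ of a function $g$ on $\D$ are defined by
\begin{equation}\label{eqMult}
b_q\,g(\nu_q)=m_q+\sum_{p\,:\,q\rightarrow p}b_p\,g(\nu_p).
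\end{equation}
When $g=\hat u$, the number $m_q$ is the Lelong number at $q$ of the strict transform of the current $dd^cu$.

\begin{lemma}\label{Cluster}
Formula (\ref{eqMult}) defines a bijection between the formal singularities and the families of nonnegative real numbers $m_p$ satisfying the proximity inequalities
\begin{equation}\label{eqProx}
m_p\ge\sum_{q\,:\,q\rightarrow p}m_q.
\end{equation}
Moreover $e(g)=\sum_pm_p^2$.
\end{lemma}

\begin{proof}
By (\ref{eqMult}), each value of $g$ is a finite linear combination of the $m_p$ with nonnegative coefficients. For algebraic singularities, the nonnegativity of the $m_p$, the inequalities (\ref{eqProx}) and the formula for the mass are classical. The inequalities pass to pointwise limits.

Conversely, let $(m_p)$ satisfy (\ref{eqProx}), and let $g$ be the corresponding function. The set of $p$ with $m_p>0$ is countable and contains the predecessors of its elements. Write it as an increasing union of finite sets $K_j$ with the same property. The family obtained by replacing $m_p$ by $0$ outside $K_j$ corresponds to the function
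\begin{equation}\label{eqTrunc}
\nu\mapsto\sum_{p\in K_j}c_{j,p}\,\nu(\fp_p),\qquad\mbox{where }c_{j,p}=m_p-\sum_{q\in K_j,\ q\rightarrow p}m_q\ge0.
\end{equation}
These functions increase to $g$. Replace each $c_{j,p}$ by a rational number between $(1-2^{-j})c_{j,p}$ and $(1-2^{-j-1})c_{j,p}$. We obtain algebraic singularities which still increase to $g$. The multiplicities of the $j$-th one vanish outside $K_j$, and lie between $(1-2^{-j})m_p$ and $m_p$ on $K_j$. Their masses therefore tend to $\sum m_p^2$.
\end{proof}

\begin{definition}
The \textit{cluster} of a formal singularity $g$ is the set of points $p$ with $m_p(g)>0$. Two formal singularities are \textit{equisingular}, or have the same \textit{Enriques diagram}, if there is a bijection between their clusters which preserves the order of the points, the proximity relation and the multiplicities.
\end{definition}

We will need the following facts from \cite{FJ1} and \cite{FJ2}. The set $\D$ is contained in the valuative tree $\V$, a compact rooted tree with root $\nu_o$, and it meets every segment which is not a point. The tree is parametrized by the skewness $\alpha:\V\rightarrow[1,\infty]$. We put $\mu\cdot\nu=\alpha(\mu\wedge\nu)$. For $\mu\in\D$, this is a continuous function of $\nu\in\V$. An irreducible germ $f$ defines an end $\nu_f$ of $\V$, and
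$$
\mu(f)=\ord(f)\,\mu\cdot\nu_f,\qquad\mu(\fp_p)=b_p\,\mu\cdot\nu_p.
$$
If the strict transform of $f$ meets $E_p$ transversally at a free point $q$, then $\nu_p<\nu_q<\nu_f$. If $q$ is proximate to $p$ and $s$, then $\nu_q$ lies on the segment joining $\nu_p$ to $\nu_s$. Finally, the formal singularities correspond bijectively to the positive Radon measures $\rho$ on $\V$, through
$$
g_\rho(\mu)=\int\mu\cdot\nu\ d\rho(\nu).
$$
The tree measure of $u$ is the measure corresponding to $\hat u$, and it gives the value $\lambda(u)$ to $\V$.

Let us call a polynomial $f$ a \textit{controlled curve} if it is irreducible in $R$ and if, with $b=\ord(f)$, there is a constant $c<1$ such that
\begin{equation}\label{eqControl}
|f|\le e^{cb}|z|^b\mbox{ on }B_1,\qquad|f|\ge e^{-cb}|z|^b\mbox{ on }B_1\cap\{|x|<|y|\}.
\end{equation}
For instance, $y$ is a controlled curve.

\begin{lemma}\label{Controlled}
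Let $g$ be a formal singularity. Suppose that for every point $p$ of its cluster there is a controlled curve $f$ with $\nu_p\le\nu_f$. Then $g$ is convergent.
\end{lemma}

\begin{proof}
Let $\mathcal S\subset\V$ be the closure of the union of the segments $[\nu_o,\nu_f]$, where $f$ runs over the controlled curves. The functions (\ref{eqTrunc}) correspond to measures on $\mathcal S$, each of which gives the value $m_o$ to $\V$. Taking a weak cluster point, we see that $g=g_\rho$ for a measure $\rho$ on $\mathcal S$.

Let $\W$ be the set of psh functions $v$ on $B_1$ such that $v\le\log|z|+1$ everywhere and $v\ge\log|z|-1$ where $|x|<|y|$. It is convex and compact in $L^1_{\rm loc}$, and its elements have Lelong number $1$. It contains $\ord(f)^{-1}\log|f|$ for every controlled curve $f$.

We first show that for every probability measure $\sigma$ on $\mathcal S$ there is $v\in\W$ with $\hat v\ge g_\sigma$. Given $\mu_1,\ldots,\mu_l\in\D$, consider the set of $(t_1,\ldots,t_l)\in\RR^l$ such that some $v\in\W$ satisfies $\hat v(\mu_i)\ge t_i$ for all $i$. It is convex and closed, by (P1). It contains $(\mu_i\cdot\nu)_i$ whenever $\nu\le\nu_f$ for a controlled curve $f$, and hence for all $\nu\in\mathcal S$. It therefore contains the barycenter $(g_\sigma(\mu_i))_i$. Thus the closed subsets $\{v\mid\hat v(\mu)\ge g_\sigma(\mu)\}$ of $\W$, for $\mu\in\D$, have the finite intersection property, and our assertion follows by compactness.

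Now fix $\mu\in\D$. By Lemma \ref{Envelope}, it suffices to find a psh function $u$ on $B_1$, bounded above, with $\hat u\ge g$ and $\hat u(\mu)=g(\mu)$. Let $J=[\nu_o,\mu]$. Each connected component $U$ of $\V\setminus J$ is open, and consists of the valuations lying above a point $\tau\in J$ in one given direction. In particular $\mu\cdot\nu=\alpha(\tau)$ for $\nu\in U$. Since $\rho$ is a Radon measure, we can write
$$
\rho=\rho|_J+\sum_{i\ge1}c_i\sigma_i,
$$
where the sum is at most countable, $c_i>0$, and $\sigma_i$ is a probability measure on $\mathcal S\cap U_i$ for a component $U_i$, attached to $J$ at $\tau_i$. The singularity of $\rho|_J$ is bounded on $\D$, so its mass is finite. By Theorem \ref{Finite} it equals $\hat v_0$ for a psh function $v_0\le0$ on $B_1$. For $i\ge1$, choose $v_i\in\W$ with $\hat v_i\ge g_{\sigma_i}$.

We claim that $\hat v_i(\mu)=g_{\sigma_i}(\mu)$. The tree measure $\sigma$ of $v_i$ is a probability measure. For $\nu'\in\D\cap U_i$, put $\eta=\alpha(\nu')-\alpha(\tau_i)>0$. Then
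$$
\alpha(\tau_i)+\eta\,\sigma_i(\{\nu\ge\nu'\})\le g_{\sigma_i}(\nu')\le g_\sigma(\nu')\le\alpha(\tau_i)+\eta\,\sigma(U_i).
$$
As $\nu'$ decreases to $\tau_i$, the sets $\{\nu\ge\nu'\}$ increase to $U_i$. Hence $\sigma(U_i)=1$, and $\hat v_i(\mu)=\alpha(\tau_i)=g_{\sigma_i}(\mu)$, as claimed.

The series $u=v_0+\sum c_iv_i$ converges in $L^1_{\rm loc}$ to a psh function which is bounded above, and $\hat u\ge g$. The remainder $\sum_{i>N}c_iv_i$ is $\sum_{i>N}c_i$ times an element of $\W$. By (P1), its contribution to $\hat u(\mu)$ is at most $C_\mu\sum_{i>N}c_i$, which tends to $0$. Thus $\hat u(\mu)=g(\mu)$.
\end{proof}

\begin{theorem}\label{Enriques}
Every formal singularity in two variables is equisingular to a convergent one.
\end{theorem}

\begin{proof}
Let $K$ be the cluster of $g$, which we may assume to be nonempty. Enumerate $K$ so that each point comes after its predecessors. Following this enumeration, we will define an injective map $q\mapsto q'$ from $K$ to the set of infinitely near points, preserving immediate predecessors and proximity. At the same time we will define controlled curves $f_q$ such that
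\begin{equation}\label{eqInd}
\nu_{s'}\le\nu_{f_q}\mbox{ and }\ord(f_q)\mbox{ divides }b_{s'},\quad\mbox{whenever }s=q\mbox{ or }q\rightarrow s.
\end{equation}
We begin with $o'=o$ and $f_o=y$. Let $q\ne o$ be the next point, and let $p$ be its immediate predecessor.

Suppose that $q$ is satellite, and proximate to $p$ and $s$. Then $p\rightarrow s$, and so $p'\rightarrow s'$. Let $q'$ be the point where $E_{p'}$ meets the strict transform of $E_{s'}$, and let $f_q=f_p$. Since $\nu_{q'}$ lies between $\nu_{p'}$ and $\nu_{s'}$ and $b_{q'}=b_{p'}+b_{s'}$, condition (\ref{eqInd}) for $q$ follows from the same condition for $p$.

Suppose that $q$ is free. Put $b=b_{p'}$ and $F=f_p^{\,b/\ord(f_p)}$. For every $\mu\in\D$ we have
$$
\mu(F)=b\,\mu\cdot\nu_{f_p}\ge b\,\mu\cdot\nu_{p'}=\mu(\fp_{p'}),
$$
so $F$ belongs to the complete ideal $\fp_{p'}$. Let $L\subset\fp_{p'}$ be a finite dimensional space of polynomials which contains $F$ and generates $\fp_{p'}$. The polynomial $F$ satisfies the inequalities (\ref{eqControl}). All elements of $L$ have order at least $b$, so those close enough to $F$ satisfy (\ref{eqControl}) too, with a slightly larger constant $c<1$. We take for $f_q$ a general element of $L$ close to $F$. It is a controlled curve of order $b$. Its strict transform meets $E_{p'}$ transversally at a free point $q'$, which is different from the finitely many points already chosen. We have $b_{q'}=b$ and $\nu_{p'}<\nu_{q'}<\nu_{f_q}$, so (\ref{eqInd}) holds for $q$.

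Give each point $q'$ the multiplicity $m_q(g)$, and all other points the multiplicity $0$. By Lemma \ref{Cluster} this defines a formal singularity equisingular to $g$. It is convergent by (\ref{eqInd}) and Lemma \ref{Controlled}.
\end{proof}

\begin{corollary}\label{Plane}
Let $(m_p)$ be any family of nonnegative real numbers satisfying the proximity inequalities. Then some closed positive $(1,1)$-current near the origin of $\CC^2$ has the Enriques diagram of this family. All formal singularities with this diagram are convergent if and only if
$$
\sum_pm_p^2<\infty.
$$
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{Enriques}. By Lemma \ref{Cluster}, all formal singularities with the given diagram have mass $\sum m_p^2$. Since $\Phi_*g$ is equisingular to $g$ for $\Phi\in\G$, the second assertion follows from Corollary \ref{Main}.
\end{proof}

\begin{example}
Let $C$ be a smooth formal curve, let $p_1=o,p_2,\ldots$ be its successive infinitely near points, and let $\gamma>0$. Let $g_{C,\gamma}$ have multiplicity $i^{-\gamma}$ at $p_i$ and $0$ elsewhere. Its measure is
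$$
\sum_{i\ge1}\left(i^{-\gamma}-(i+1)^{-\gamma}\right)\delta_{\nu_{p_i}},
$$
which has no mass on curves. Then $g_{C,\gamma}$ is convergent for every $C$ if and only if $\gamma>\frac12$, whereas it is bounded only for $\gamma>1$. When $C$ is the line $y=0$, it is convergent for every $\gamma$.
\end{example}

\begin{proof}
The mass is $\sum i^{-2\gamma}$, and the supremum of $g_{C,\gamma}$ is $\sum i^{-\gamma}$. The group $\G$ permutes the smooth formal curves transitively, so the first assertion follows from Corollary \ref{Main}. The last one follows from Lemma \ref{Controlled}.
\end{proof}

\begin{example}
There is a positive measure on $\V$ which is dominated by a tree measure but is not a tree measure.
\end{example}

\begin{proof}
For $k\ge1$ let $f_k=k^{-1}xy-x^3-y^3$. The curve $f_k=0$ is the image of the irreducible nodal cubic $f_1=0$ under the homothety of ratio $1/k$. Let $C_k$ and $C_k'$ be its branches tangent to $y=0$ and to $x=0$. The $f_k$ lie in a compact set of nonzero cubic polynomials, so $u=\sum2^{-k}\log|f_k|$ is psh. Its tree measure dominates $\rho=\sum2^{-k}\delta_{\nu_{C_k}}$.

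Suppose that $\rho$ is the tree measure of a psh function $v$ on $B_r$. By \cite{FJ2}, a tree measure has mass at a convergent branch exactly when the current has positive generic Lelong number along that branch. Thus $dd^cv$ has positive generic Lelong number along each $C_k$. Choose a path joining $C_1$ to $C_1'$ in the regular part of the cubic $f_1=0$. For large $k$ its image under the homothety lies in $B_r$, so $C_k$ and $C_k'$ belong to the same irreducible component of $\{f_k=0\}\cap B_r$. By Siu's theorem \cite{Si}, $dd^cv$ has positive generic Lelong number along $C_k'$ as well. This is impossible, since $\rho$ has no mass at $\nu_{C_k'}$.
\end{proof}

\begin{thebibliography}{ACCP}

\bibitem[ACCP]{ACCP} P. {\AA}hag, U. Cegrell, R. Czy\.z and H. H. Pham, \textit{Monge--Amp\`ere measures on pluripolar sets}, J. Math. Pures Appl. 92 (2009), 613--627.

\bibitem[B1]{B1} Z. B{\l}ocki, \textit{On the definition of the Monge--Amp\`ere operator in $\CC^2$}, Math. Ann. 328 (2004), 415--423.

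\bibitem[B2]{B2} Z. B{\l}ocki, \textit{The domain of definition of the complex Monge--Amp\`ere operator}, Amer. J. Math. 128 (2006), 519--530.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \textit{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008), 449--494.

\bibitem[Ca]{Ca} E. Casas-Alvero, \textit{Singularities of plane curves}, London Math. Soc. Lecture Note Series 276, Cambridge University Press, 2000.

\bibitem[Ce]{Ce} U. Cegrell, \textit{The general definition of the complex Monge--Amp\`ere operator}, Ann. Inst. Fourier 54 (2004), 159--179.

\bibitem[D1]{D1} J.-P. Demailly, \textit{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[D2]{D2} J.-P. Demailly, \textit{Estimates on Monge--Amp\`ere operators derived from a local algebra inequality}, in Complex Analysis and Digital Geometry, Uppsala University, 2009, 131--143.

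\bibitem[FJ1]{FJ1} C. Favre and M. Jonsson, \textit{The valuative tree}, Lecture Notes in Math. 1853, Springer, 2004.

\bibitem[FJ2]{FJ2} C. Favre and M. Jonsson, \textit{Valuative analysis of planar plurisubharmonic functions}, Invent. Math. 162 (2005), 271--311.

\bibitem[H]{H} A. Hirschowitz, \textit{La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables}, Manuscripta Math. 50 (1985), 337--388.

\bibitem[OT]{OT} T. Ohsawa and K. Takegoshi, \textit{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204.

\bibitem[R]{R} A. Rashkovskii, \textit{Analytic approximations of plurisubharmonic singularities}, Math. Z. 275 (2013), 1217--1238.

\bibitem[RS]{RS} A. Rashkovskii and R. Sigurdsson, \textit{Green functions with singularities along complex spaces}, Internat. J. Math. 16 (2005), 333--355.

\bibitem[Sh]{Sh} E. Shustin, \textit{Analytic order of singular and critical points}, Trans. Amer. Math. Soc. 356 (2004), 953--985.

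\bibitem[Si]{Si} Y.-T. Siu, \textit{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem[SH]{SH} I. Swanson and C. Huneke, \textit{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Series 336, Cambridge University Press, 2006.

\bibitem[X]{X} M. Xia, \textit{Transcendental b-divisors I: Correspondence with currents}, arXiv:2603.14348.

\bibitem[ZS]{ZS} O. Zariski and P. Samuel, \textit{Commutative algebra}, Volume II, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
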